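\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,indentfirst}

\newcommand{\demo}{\noindent{\bf Proof. }}
\newcommand{\fim}{\hfill$\square$\par\medskip}
\newcommand{\claim}[2]{\par\medskip\noindent{\it Claim #1: #2}\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\OX}{\mathcal{O}(X,\alpha,L)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

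\begin{document}

\begin{center}
{\large THE IDEALS OF CROSSED PRODUCTS BY PARTIAL ENDOMORPHISMS\\ AND OF GROUPOIDS WITH PROPERTY A}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $G$ be an \'etale groupoid with unit space $X$ and let $A$ be its reduced $C^*$-algebra, possibly twisted. An ideal $I$ of $A$ determines, for each $x\in X$, an ideal $I_x$ in a $C^*$-algebra of the isotropy group at $x$. The first section describes these fibers, together with a form of property A which holds for amenable groupoids and for all actions of exact groups.

In the second section we prove, under property A, a strong faithfulness property of a conditional expectation defined in the bidual of $A$.

From this we deduce in the third section that $I\mapsto(I_x)$ is a bijection from the ideals of $A$ onto the invariant upper semicontinuous families of ideals. No further condition is placed on the isotropy groups, and $G$ need not be Hausdorff or second countable. When $G$ is second countable we prove that every primitive ideal is induced from an isotropy group, and we determine the topology of $\Prim A$.

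The last section shows that these results hold for all actions of a countable group exactly when the group is exact. It ends with the case of the crossed product by a partial endomorphism.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

In \cite{ER} Exel and Royer attached a $C^*$-algebra $\OX$ to a local homeomorphism $\sigma$ from an open subset of a compact Hausdorff space $X$ into $X$. They proved that its gauge-invariant ideals correspond to the open invariant subsets of $X$, and that there are no other ideals if $\sigma$ is topologically free on every closed invariant set. Periodic points may produce further ideals, and all of these were found by Katsura \cite{Ka}. Commuting local homeomorphisms were studied in \cite{SW} and \cite{BCS}.

These algebras come from amenable \'etale groupoids. If such a groupoid is Hausdorff and second countable, every primitive ideal is induced from an isotropy group. This is the Effros--Hahn conjecture, proved in \cite{Sau}, \cite{GR} and \cite{IW}. It implies that an ideal is determined by its isotropy fibers \cite[2.10]{CN2}, a statement extended to non-Hausdorff groupoids in \cite{GH}. It does not say which families of fibers occur or, equivalently, what the topology of the primitive ideal space is. Christensen and Neshveyev solved this problem for abelian isotropy groups \cite{CN3}, for a class containing the groups of local polynomial growth \cite{CN4}, and for graded groupoids with essentially central isotropy \cite{CN5}. The general amenable case is recorded as open in \cite{CN5}. Without amenability an ideal need not be determined by its fibers, and \cite[Question 2.4]{CN2} asks when it is. Earlier results in that setting concern maximal ideals \cite{CN2}, or conditions under which all ideals come from open sets, as in \cite{Si} and \cite{Kaw}.

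In this paper we remove the restrictions on the isotropy and we weaken amenability to property A. For any twisted \'etale groupoid with this property we prove (Theorem \ref{main}) that the ideals of the reduced algebra correspond bijectively to the conjugation invariant families $(J_x)$ of ideals of the isotropy algebras for which
$$x\longmapsto\|\vt_x(a)+J_x\|$$
is upper semicontinuous for every positive $a$. Here $\vt_x$ is restriction to the isotropy group at $x$. In particular Theorem A of \cite{CN4} holds with no growth hypothesis (Corollary \ref{fell}). For second countable groupoids we also prove the Effros--Hahn statement in this generality (Theorem \ref{EH}). Thus it holds for $C_0(X)\rtimes_r\Gamma$ whenever $\Gamma$ is a countable exact group and $X$ is second countable, whatever the stabilizers are. Exactness cannot be weakened here (Theorem \ref{exact}).

The language of isotropy fibers is taken from \cite{CN1} and \cite{CN2}. Our proofs borrow three other ideas: localization by almost invariant partitions of unity, from coarse geometry (see \cite{Sa}); Frol\'{\i}k's lemma on extremally disconnected spaces \cite{Fr}; and Day's convexity argument, as used for amenable actions in \cite{AD1}. The main step is to replace the partitions supplied by property A with partitions which commute exactly with the isotropy. This is possible even when the isotropy is not amenable.

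\section{The isotropy fibers of an ideal}

In this section we fix the notation, describe the fibers of an ideal and introduce property A. Ideals are closed and two-sided, and representations are nondegenerate.

\subsection{Definitions and basic results}

Let $G$ be an \'etale groupoid with range and source maps $r,s$, whose unit space $X$ is locally compact Hausdorff. We do not assume that $G$ is Hausdorff or second countable. Write $G^x=r^{-1}(x)$ and let $G_x^x$ be the isotropy group at $x$. Fix a Fell line bundle $\Sigma$ over $G$. The untwisted case is $\Sigma=G\times\C$.

For an open bisection $W$, let $C_c(W)$ be the space of continuous compactly supported sections of $\Sigma$ over $W$, extended by zero. We call such sections {\it monomials}. They act by left convolution on $\ell^2(G)=\bigoplus_{g\in G}\Sigma_g$, and their closed linear span is
$$A=C_r^*(G,\Sigma).$$
The algebra $\ell^\infty(G)$ acts on the same space by multiplication. The subalgebra $C_0(X)$ of $A$, which contains an approximate unit of $A$, lies in $\ell^\infty(G)$ by composition with $r$. For $f\in\ell^\infty(G)$ and $a\in C_c(W)$ we have
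\begin{equation}\label{shift}
a^*fa=a^*a\,f^W,
\end{equation}
where $f^W(g)=f(kg)$ if there is $k\in W$ with $s(k)=r(g)$, and $f^W(g)=0$ otherwise.

Let $\cU$ be the $C^*$-algebra generated by $A$ and $\ell^\infty(G)$. In the bidual $\cU^{**}$ consider the abelian von Neumann algebras
$$\cC=(C_0(X)+\C1)^{**}\subseteq\cR=\ell^\infty(G)^{**}.$$
States and representations of $A$ are always extended unitally and normally to $(A+\C1)^{**}$. For a compact set $F\subseteq X$, let $p_F\in\cC$ be the infimum of the functions $q\in C_c(X)$ with $0\le q\le1$ and $q=1$ on $F$. This projection should not be confused with the characteristic function of $F$ in $\ell^\infty(G)$. The projections $p_x=p_{\{x\}}$ are minimal in $\cC$ and mutually orthogonal.

\begin{definition}
For $x\in X$ put $\vt_x(a)=p_xap_x$ and $A_x=\vt_x(A)$. The fiber $I_x$ of an ideal $I$ of $A$ is the closure of $\vt_x(I)$. A state of $A$ is concentrated at $x$ if its restriction to $C_0(X)$ is evaluation at $x$.
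\end{definition}

For trivial $\Sigma$ the facts in this subsection are essentially contained in \cite{CN2}.

\begin{lemma}\label{basic}
a) $A_x$ is a $C^*$-completion of the twisted group algebra of $G_x^x$, whose norm dominates the reduced norm. On monomials $\vt_x$ is restriction to $G_x^x$. Every positive element of $A_x$ is $\vt_x(a)$ for some $a\ge0$.

b) $I_x$ is an ideal of $A_x$.

c) The states concentrated at $x$ are the states $\varphi\circ\vt_x$, with $\varphi$ a state of $A_x$.
\end{lemma}

\demo Let $a\in C_c(W)$. If $y\notin s(W)$ then $ap_y=0$. If $k\in W$ goes from $y$ to $z$ then $ap_y=p_za$, and this element depends only on $a(k)$. Hence a monomial is either killed by $\vt_x$ or commutes with $p_x$. On the $C^*$-algebra $A\cap\{p_x\}'$ the map $\vt_x$ is a $*$-homomorphism. Its range is closed and contains the images of all monomials, so it equals $A_x$. The action of $A_x$ on $\ell^2(G_x^x)$ is the regular representation. This proves a). Part b) holds because $\vt_x(ab)=\vt_x(a)\vt_x(b)$ when $a$ or $b$ commutes with $p_x$. For c), note that a state is concentrated at $x$ exactly when its value at $p_x$ is $1$. \fim

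From now on we identify the states of $A_x$ with the states of $A$ concentrated at $x$. Such a state vanishes on $I$ if and only if it vanishes on $I_x$.

For an ideal $Q$ of $A_x$, let $\Ind(x,Q)$ be the intersection of the kernels of the GNS representations of $A$ given by the states of $A_x$ which vanish on $Q$. This is the usual induced ideal. A state vanishes on an ideal if and only if its GNS representation does, so
\begin{equation}\label{galois}
I\subseteq\Ind(x,Q)\iff I_x\subseteq Q.
\end{equation}
The states concentrated at $x$ form a face, so pure states of $A_x$ are pure on $A$. It follows that $\Ind(x,Q)$ is primitive when $Q$ is primitive.

\begin{definition}
Let $J=(J_x)_{x\in X}$, where $J_x$ is an ideal of $A_x$.

a) $J$ is invariant if $aJ_{s(k)}a^*\subseteq J_{r(k)}$ for all $a\in C_c(W)$ and $k\in W$. That is, $J$ is preserved by conjugation by the elements of $G$.

b) $J$ is upper semicontinuous if $x\mapsto\|\vt_x(a)+J_x\|$ is an upper semicontinuous function for each $a\in A_+$.

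c) $I(J)=\bigcap_x\Ind(x,J_x)$.
\end{definition}

By density it suffices to check b) for $a=b^*b$, with $b$ a finite sum of monomials. By (\ref{galois}), $I(J)$ is the largest ideal whose fiber at each $x$ lies in $J_x$.

\begin{proposition}\label{necessary}
The fibers of an ideal $I$ of $A$ form an invariant upper semicontinuous family.
\end{proposition}

\demo Invariance follows from $a\vt_{s(k)}(b)a^*=\vt_{r(k)}(aba^*)$. For $a\ge0$, the number $\|\vt_x(a)+I_x\|$ is the maximum of $\varphi(a)$ over the states concentrated at $x$ which vanish on $I$, and it is $0$ if there are none. If $x_i\to x$ and $\varphi_i$ is such a state at $x_i$, every weak$^*$ cluster point of $(\varphi_i)$ is such a state at $x$. \fim

\subsection{Property A}

If $\mu$ is a measure on $G^{s(k)}$, denote by $k\mu$ its image on $G^{r(k)}$ under $h\mapsto kh$.

\begin{definition}\label{defA}
$G$ has property A if for every compact $K\subseteq G$ and $t>0$ there are a compact $K'\subseteq G$ and probability measures $\mu_g$ on $G^{r(g)}\cap(K'\cup X)$, for $g\in G$, such that
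$$\|k\mu_g-\mu_{kg}\|_1\le t\quad\text{whenever }k\in K\text{ and }s(k)=r(g).$$
\end{definition}

This is Yu's property A, imposed uniformly on the source fibers. It is a version of amenability at infinity \cite{AD2} with no continuity requirement. Only the $\mu_g$ with $r(g)\in r(K)\cup s(K)$ matter, since the others may be taken to be point masses at units. There are two main classes of examples.

\begin{itemize}
\item Amenable groupoids have property A. Take for $\mu_g$ the normalized restriction to $G^{r(g)}$ of a compactly supported approximately invariant density.
\item A discrete group $\Gamma$ has property A if and only if it is exact \cite[Section 5.1]{BO}. In that case so does every transformation groupoid $\Gamma\ltimes X$. Identify each $G^x$ with $\Gamma$, and use at $(\gamma,x)$ the measure attached to $\gamma$.
\end{itemize}

If $G_x^x$ is amenable, \ref{basic} a) shows that $A_x$ is its twisted group $C^*$-algebra. In general the norm of $A_x$ may be exotic \cite{CN1}, but the usual Schur multiplier argument excludes this in the following case.

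\begin{proposition}\label{reduced}
If $G$ is Hausdorff and has property A, then $A_x=C_r^*(G_x^x,\Sigma)$ for all $x$.
\end{proposition}

\demo Each $a\in A$ is given by a continuous section vanishing at infinity. We must show that $\vt_x(a)=0$ if this section vanishes on $G_x^x$.

Given $K$ and $t$, let $\zeta_g=(g^{-1}\mu_g)^{1/2}$, a unit vector in the scalar $\ell^2$-space of $G$. Let $S$ be the Schur multiplier with kernel $\kappa(g,g')=\langle\zeta_g,\zeta_{g'}\rangle$. It is a contraction, and $|1-\kappa(kg,g)|\le t$ for $k\in K$. Approximating $a$ by sums of monomials, we can choose $K$ and $t$ so that $\|a-S(a)\|$ is as small as we wish.

Now $\kappa(hg,g)=0$ unless $h\in(K'\cup X)(K'\cup X)^{-1}$, and this set is covered by a finite number $n$ of bisections. So for $q\in C_c(X)$ with $0\le q\le1$ and $q(x)=1$,
$$\|\vt_x(a)\|\le\|qaq\|\le\|a-S(a)\|+n\sup_hq(r(h))\,|a(h)|\,q(s(h)).$$
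The last term tends to $0$ as the support of $q$ shrinks to $x$. \fim

\section{A conditional expectation in the bidual}

We enlarge $A$ to an algebra $D$ which has a conditional expectation $E$ onto the commutant of $\cC$ in $D$. The main result of the section is that, under property A, a state which vanishes on $E(d)$, with $d\ge0$, also vanishes on $d$.

\subsection{The algebra $D$}

For a monomial $a$, let $a=v_a|a|$ be its polar decomposition in $\cU^{**}$. Let $\cV$ be the set consisting of $1$ and all the $v_a$. Since $v_a$ is the strong$^*$ limit of the monomials $a(|a|+1/n)^{-1}$, each $v\in\cV$ satisfies $v^*\cC v\subseteq\cC$ and $v^*\cR v\subseteq\cR$. Moreover $v_a^*=v_{a^*}$, $v_av_b=v_{ab}$, and
$$fv=v(v^*fv)\quad\text{for }f\in\cR.$$
Hence
$$D=\overline{\rm span}\{vc:v\in\cV,\ c\in\cC\}\subseteq(A+\C1)^{**}$$
is a $C^*$-algebra containing $A$ and $\cC$. Put $B=D\cap\cC'$. Then $v^*Bv\subseteq B$ for all $v\in\cV$.

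By a {\it partition} we mean a finite family of projections of $\cC$ with sum $1$. Partitions are directed by refinement. The next lemma is Frol\'{\i}k's \cite{Fr}, and we include its proof.

\begin{lemma}\label{frolik}
For each $v\in\cV$ there is a partition $e_0,e_1,e_2,e_3$ such that $ve_0\in B$ and $e_ive_i=0$ for $i=1,2,3$.
\end{lemma}

\demo By Zorn's lemma there is a maximal projection $e\in\cC$ with $eve=0$. The projections $e'=vev^*$ and $e''=v^*ev$ are orthogonal to $e$, and $e've'=e''ve''=0$. Put $e_1=e$, $e_2=e'$, $e_3=e''(1-e')$ and $e_0=1-e_1-e_2-e_3$.

Let $f\le e_0$ be a projection of $\cC$. Then $evf=ve''f=0$ and $fve=fe'v=0$. So, by maximality of $e$, $fvf=0$ implies $f=0$. For arbitrary $f\le e_0$ this applies to $f(1-v^*fv)$, and gives $f\le v^*fv$. Therefore $vf=fvf$. The same argument for $v^*$ gives $fv=fvf$. Thus $v$ commutes with all projections below $e_0$, and $ve_0\in B$. \fim

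\begin{proposition}\label{expect}
For each $d\in D$ the limit over all partitions
$$E(d)=\lim_{\cP}\sum_{e\in\cP}ede$$
exists in norm. The map $E$ is a conditional expectation onto $B$, and:

a) $B$ is the closed span of elements of the form $vc$ which lie in $B$, with $v\in\cV$ and $c\in\cC$;

b) $E(v^*dv)=v^*E(d)v$ for $v\in\cV$;

c) $p_xE(a)=\vt_x(a)$ for $a\in A$ and $x\in X$.
\end{proposition}

\demo For $d=vc$ the sum equals $ve_0c$ as soon as $\cP$ refines the partition in \ref{frolik}. The sums define unital completely positive maps which fix $B$. This gives the first assertions and a). For b), use the partitions $\{v^*ev:e\in\cP\}\cup\{1-v^*v\}$, which become arbitrarily fine below $v^*v$. Part c) holds because $p_x$ is minimal in $\cC$ and commutes with $E(a)$. \fim

\subsection{The localization theorem}

Property A enters through the following lemma. It is important that $n$ does not depend on $\cP$.

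\begin{lemma}\label{partitions}
Suppose that $G$ has property A. Given a finite set $\cV_0\subseteq\cV$ and $t>0$, there is $n$ with the following property. For every partition $\cP$ there are finitely many positive elements $f_j\in\cR$, with sum $1$, such that:

a) each $f_j$ is dominated by a sum of at most $n$ distinct members of $\cP$;

b) $\sum_j|v^*f_jv-v^*vf_j|\le t$ for each $v\in\cV_0$.
\end{lemma}

\demo Consider first any family $\nu=(\nu_g)$ of real measures on $G^{r(g)}\cap(K'\cup X)$, with $K'$ compact and $\|\nu\|=\sup_g\|\nu_g\|_1<\infty$. For $c\in C_0(X)+\C1$ define $M_\nu(c)\in\ell^\infty(G)$ by
$$M_\nu(c)(g)=\sum_h\nu_g(h)\,c(s(h)).$$
Write $K'\cup X$ as a disjoint union of sets $K_1=X,K_2,\dots,K_n$, where for $l\ge2$ there is a monomial $a_l$ of norm at most $1$ with $|a_l(h)|=1$ for $h\in K_l$. Put $a_1=1$ and $m_l(g)=\nu_g(K_l)$. Then
\begin{equation}\label{formula}
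M_\nu(c)=\sum_{l=1}^nm_l\,a_lca_l^*,\qquad\sum_l|m_l|\le\|\nu\|.
\end{equation}
This formula extends $M_\nu$ to a normal map $\cC\to\cR$. It also shows that for every partition $\cQ$,
\begin{equation}\label{variation}
\sum_{c\in\cQ}|M_\nu(c)|\le\|\nu\|.
\end{equation}

Choose monomials defining the elements of $\cV_0\setminus\{1\}$, and let $K$ be the union of their supports. Take $\mu$ as in \ref{defA} and put $M=M_\mu$. This map is positive and unital. Let $n$, $a_l$ and $m_l$ be the data of (\ref{formula}) for $\mu$, and let $v_l$ be the polar part of $a_l$.

Given $\cP$, choose a partition $\cQ$ which refines $\{v_l^*ev_l:e\in\cP\}\cup\{1-v_l^*v_l\}$ for every $l$. We claim that the elements $M(c)$, $c\in\cQ$, have the required properties. For $c\in\cQ$, each $a_lca_l^*\le v_lcv_l^*$ lies below one member of $\cP$. Since $m_l\ge0$ and $\sum_lm_l=1$, this gives a).

Let $a$ be one of the chosen monomials and $v=v_a$. Put $\nu_g=k^{-1}\mu_{kg}-\mu_g$ if there is $k$ in the support of $a$ with $s(k)=r(g)$, and $\nu_g=0$ otherwise. This family is of the kind considered above, and $\|\nu\|\le t$. By (\ref{shift}),
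$$a^*M(c)a-a^*aM(c)=a^*aM_\nu(c)$$
for $c\in C_0(X)+\C1$, and by normality for all $c\in\cC$. Now $a^*M(c)a=a^*a\,v^*M(c)v$, and $v^*v$ is the support of $a^*a$. Therefore
$$v^*M(c)v-v^*vM(c)=v^*vM_\nu(c),$$
and b) follows from (\ref{variation}). \fim

The elements $f_j$ need not commute with $B$. Most of the next proof is devoted to correcting this.

\begin{theorem}\label{local}
Suppose that $G$ has property A. Let $\psi$ be a state of $D$ and $d\in D_+$. If $\psi(E(d))=0$ then $\psi(d)=0$.
\end{theorem}

\demo Extend $\psi$ to a state of the $C^*$-algebra $\cU^{**}$ and let $(\pi,H,\xi)$ be its GNS representation, which need not be normal. We work in $B(H)$, omit $\pi$ from the notation, and write $\psi=\langle\,\cdot\,\xi,\xi\rangle$ on all of $B(H)$. Consider the abelian von Neumann algebras
$$P=\pi(\cR)'',\qquad Z=P\cap\pi(B)'.$$
Note that $Z$ contains $\pi(\cC)$. For $v\in\cV$ we have $v^*Pv\subseteq P$. Also $v^*Zv\subseteq Z$, because for $z\in Z$ and $b\in B$,
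$$v^*zv\,b=v^*z(vbv^*)v=v^*(vbv^*)zv=b\,v^*zv.$$
Let $H_1$ be the closure of $Z\xi$. Since $E(d)\xi=0$ and $E(d)$ commutes with $Z$, we have $E(d)H_1=0$.

Fix $\eps>0$. Call a projection $e\in\cC$ {\it small} if $\langle d\eta,\eta\rangle\le\eps\|\eta\|^2$ for all $\eta\in eH_1$. A {\it small decomposition} is a finitely supported family $(f_e)$ in $P$, indexed by the small projections, with $0\le f_e\le e$ and $\sum_ef_e=1$.

\claim{1}{For each finite $\cV_0\subseteq\cV$ and $t>0$ there is a small decomposition with $\sum_e|v^*f_ev-v^*vf_e|\le t$ for all $v\in\cV_0$.}

Take $n$ from \ref{partitions}, and then a partition $\cP$ with $\|E(d)-\sum_{e\in\cP}ede\|\le\eps/n$. As $E(d)$ kills $H_1$, we get $\|d^{1/2}\eta\|^2\le(\eps/n)\|\eta\|^2$ for $e\in\cP$ and $\eta\in eH_1$. By the Cauchy--Schwarz inequality, any sum of at most $n$ distinct members of $\cP$ is small. Assign to each $f_j$ of \ref{partitions} such a sum dominating it, and add the $f_j$ assigned to the same projection. This proves the claim.
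\medskip

Choose such a decomposition $f^i$ for each index $i=(\cV_0,t)$. Limits in $i$ will be taken along a fixed ultrafilter containing the tails of this directed set. For a bounded family $F=(F_e)$ in $P$, define
$$m(F)=\lim_i\sum_ef_e^iF_e\in P,$$
the limit being $\sigma$-weak. The map $f\mapsto v^*fv$ is multiplicative on $P$, so Claim 1 gives
\begin{equation}\label{equiv}
v^*m(F)v=m(v^*Fv)\quad\text{for }v\in\cV.
\end{equation}

\claim{2}{If every $F_e$ lies in $Z$, then $m(F)\in Z$.}

By \ref{expect} a) it suffices to show that $m(F)$ commutes with each $b=vc\in B$. For $f\in P$ we have $bf-fb=b(v^*vf-v^*fv)$. Since $b$ commutes with the $F_e$,
$$\Big[b,\sum_ef_e^iF_e\Big]=b\sum_e(v^*vf_e^i-v^*f_e^iv)F_e.$$
The right side tends to $0$ in norm, and the claim follows.

\claim{3}{For each finite $\cV_0\subseteq\cV$ and $\delta>0$ there is a small decomposition $(z_e)$, with all $z_e\in Z$, such that $\sum_{v\in\cV_0}\sum_e\psi(|v^*z_ev-v^*vz_e|)<\delta$.}

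There is a normal conditional expectation $T:P\to Z$. Indeed, take a maximal family of normal states of $P$ whose restrictions to $Z$ have orthogonal supports, and apply the Radon--Nikodym theorem below each support.

The small decompositions with values in $Z$ form a convex set, which contains $T(f^i)=(T(f_e^i))_e$ for every $i$. On this set consider the affine map
$$\Delta(z)=(v^*z_ev-v^*vz_e)_{v,e},$$
with values in the $\ell^1$-direct sum of copies of $L^1(Z,\psi)$ indexed by the pairs $(v,e)$, $v\in\cV_0$. A convex set has the same weak and norm closures, so it suffices to show that $\Delta(T(f^i))\to0$ weakly.

Continuous functionals on this direct sum are given by bounded families in $Z$. Fix $v\in\cV_0$ and a bounded family $F=(F_e)$ in $Z$. The families $vFv^*$ and $v^*vF$ also lie in $Z$. By normality of $T$, Claim 2 and (\ref{equiv}),
\begin{align*}
\sum_e\psi\big(F_e\,v^*T(f_e^i)v\big)&=\psi\Big(v^*\,T\Big(\sum_ef_e^i\,vF_ev^*\Big)v\Big)\\
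&\longrightarrow\psi\big(v^*m(vFv^*)v\big)=\psi\big(m(v^*vF)\big).
\end{align*}
In the same way,
$$\sum_e\psi\big(F_e\,v^*v\,T(f_e^i)\big)=\psi\Big(T\Big(\sum_ef_e^i\,v^*vF_e\Big)\Big)\longrightarrow\psi\big(m(v^*vF)\big).$$
The two limits agree, which proves the claim.
\medskip

Choose $d_0=\sum_{j=1}^Nv_jc_j$ with $\|d-d_0\|\le\eps$, and apply Claim 3 to $\cV_0=\{v_1,\dots,v_N\}$. The map $\Phi(y)=\sum_ez_e^{1/2}yz_e^{1/2}$ is unital and completely positive. Since $z_e^{1/2}\xi\in eH_1$ and $e$ is small,
$$\psi(\Phi(d))\le\eps\sum_e\|z_e^{1/2}\xi\|^2=\eps.$$
For $v=v_j$ and $c=c_j$ we have $vc-\Phi(vc)=vc\,w$, where
$$w=v^*v-\sum_e(v^*z_ev)^{1/2}z_e^{1/2}=\frac12\sum_e\big((v^*z_ev)^{1/2}-(v^*vz_e)^{1/2}\big)^2.$$
Thus $0\le w\le1$ and $w\le\sum_e|v^*z_ev-v^*vz_e|$, so $\|w\xi\|^2\le\psi(w)<\delta$. It follows that
$$\psi(d)\le\psi(\Phi(d))+2\eps+|\psi(d_0-\Phi(d_0))|\le3\eps+\delta^{1/2}\sum_j\|c_j\|.$$
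Letting $\delta\to0$ and then $\eps\to0$ we obtain $\psi(d)=0$. \fim

\section{Correspondence between the ideals of $A$ and the families of fibers}

Throughout this section $G$ has property A. We first classify all the ideals of $A$, and then describe its primitive ideal space.

\subsection{The classification theorem}

If $\rho$ is a representation of $A$, applying \ref{local} to its vector states gives
\begin{equation}\label{faithful}
a\in A_+,\quad\rho(E(a))=0\quad\Longrightarrow\quad\rho(a)=0.
\end{equation}
Conversely $\rho(a)=0$ implies $\rho(E(a))=0$, by the formula defining $E$.

\begin{proposition}\label{injective}
If $I$ is an ideal of $A$, then $I=\bigcap_x\Ind(x,I_x)$.
\end{proposition}

\demo By (\ref{galois}) it suffices to show that a positive element $a$, with $\vt_x(a)\in I_x$ for all $x$, lies in $I$. Let $\rho$ be a representation with kernel $I$ and suppose $\rho(a)\ne0$. By (\ref{faithful}) there is a pure state $\omega$ of $\rho(B)$ with $\omega(\rho(E(a)))>0$. Let $\varphi$ be the restriction of $\omega\circ\rho\circ E$ to $A$. It is a nonzero positive functional vanishing on $I$.

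Since $\cC$ is central in $B$, the functional $\varphi$ is multiplicative on $C_0(X)$. It is nonzero there, because $C_0(X)$ contains an approximate unit of $A$. So $\varphi$ is a state concentrated at some $x$. Then $\varphi(a)=\varphi(\vt_x(a))=0$, a contradiction. \fim

Next we compute the fibers of $I(J)$. In the limit below the value $y=x$ is allowed.

\begin{proposition}\label{fibers}
Let $J$ be an invariant family, $x\in X$ and $a\in A_+$. Then
$$\vt_x(a)\in I(J)_x\iff\lim_{y\to x}\|\vt_y(a)+J_y\|=0.$$
\end{proposition}

\demo Since $I(J)_y\subseteq J_y$, the implication from left to right follows from \ref{necessary}.

For the converse, let $(\theta,H)$ be the direct sum of the GNS representations of all states $\varphi$ which are concentrated at some $y$ and vanish on $J_y$. The kernel of $\theta$ in $A$ is $I(J)$.

\claim{1}{The spaces $\theta(p_z)H$, $z\in X$, span a dense subspace, and $\theta(J_z)=0$ for all $z$.}

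Let $\xi$ be the cyclic vector of such a state $\varphi$ at $y$, and let $u\in C_c(W)$. Then $\theta(u)\xi=0$ unless $W$ contains an element $k$ with $s(k)=y$. In that case $\theta(u)\xi\in\theta(p_z)H$, where $z=r(k)$. For $b\in J_z$, invariance gives $u^*b^*bu\in J_y$, so $\|\theta(bu)\xi\|^2=\varphi(u^*b^*bu)=0$. The ideals $J_{z'}$ with $z'\ne z$ kill $\theta(p_z)H$. Since the vectors $\theta(u)\xi$ are total in $H$, the claim follows.
\medskip

By the claim and \ref{expect} c), $\theta(E(a))$ is the direct sum of the operators $\theta(\vt_y(a))$, and their norms are at most $\|\vt_y(a)+J_y\|$.

Let $\varphi$ be any state concentrated at $x$ and vanishing on $I(J)$. View it as a state of $\theta(A)$, extend it to $\theta(D)$, and compose with $\theta$. We obtain a state $\psi$ of $D$ which extends $\varphi$. For $q\in C_c(X)$ with $0\le q\le1$ and $q(x)=1$ we have $\psi(q)=1$, and so
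$$\psi(E(a))=\psi(qE(a))\le\|\theta(qE(a))\|\le\sup_yq(y)\|\vt_y(a)+J_y\|.$$
Shrinking the support of $q$ gives $\psi(E(a))=0$. By \ref{local}, $\varphi(a)=\psi(a)=0$. Thus every state of $A_x/I(J)_x$ kills $\vt_x(a)$, which means that $\vt_x(a)\in I(J)_x$. \fim

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $G$ be an \'etale groupoid with property A and let $\Sigma$ be a Fell line bundle over $G$. The map $I\mapsto(I_x)_{x\in X}$ is an order isomorphism from the ideals of $C_r^*(G,\Sigma)$ onto the invariant upper semicontinuous families of ideals $J_x\subseteq A_x$. Its inverse is $J\mapsto\bigcap_x\Ind(x,J_x)$.
\end{theorem}

\demo By \ref{necessary} and \ref{injective} it remains to prove that $J_x\subseteq I(J)_x$ when $J$ is invariant and upper semicontinuous. A positive element of $J_x$ has the form $\vt_x(a)$ with $a\ge0$, and
$$\limsup_{y\to x}\|\vt_y(a)+J_y\|\le\|\vt_x(a)+J_x\|=0.$$
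By \ref{fibers} it lies in $I(J)_x$. Both maps clearly preserve inclusions. \fim

Recall that $A_x=C_r^*(G_x^x,\Sigma)$ if $G$ is Hausdorff or $G_x^x$ is amenable.

\subsection{The primitive ideals}

\begin{theorem}\label{EH}
If $G$ is second countable and has property A, every primitive ideal of $A$ equals $\Ind(x,Q)$ for some $x\in X$ and $Q\in\Prim A_x$.
\end{theorem}

\demo Let $I$ be the kernel of an irreducible representation $(\rho,H)$. Since $A$ is separable, there is a countable family $\mathcal N$ of ideals strictly containing $I$ such that every ideal strictly containing $I$ contains one of them.

For an open bisection $W$, the set ${\rm Fix}(W)=\{s(k):k\in W,\ r(k)=s(k)\}$ is closed in $s(W)$. Fix countable bases of open bisections $W$ of $G$ and of relatively compact open sets $V$ of $X$. Let $\cF$ be the countable family of the compact sets $\overline V\cap{\rm Fix}(W)$ with $\overline V\subseteq s(W)$. Let $B_0\subseteq\rho(B)$ be the $C^*$-algebra generated by $\rho(E(A))$ and the projections $\rho(p_F)$, $F\in\cF$.

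\claim{1}{The following ideals of $B_0$ are essential: the ideal generated by $\rho(E(N))$, for $N\in\mathcal N$, and the ideal generated by $\rho(p_F)$ and $\rho(C_0(X\setminus F))$, for $F\in\cF$.}

It is enough to see that they act nondegenerately on $H$. For the second kind this follows from the normality of $\rho$. For the first, let $H_0$ be the common kernel of the operators in $\rho(E(N))$. By \ref{expect} b), $u^*E(b)u=E(u^*bu)$ for every monomial $u$ and $b\in N_+$. Hence $H_0$ is invariant under $\rho(A)$. By (\ref{faithful}) $H_0\ne H$, so $H_0=0$. This proves the claim.
\medskip

Essential ideals give dense open subsets of $\Prim B_0$, which is a Baire space \cite[3.4.13]{Di}. So there is an irreducible representation $\beta$ of $B_0$ which vanishes on none of these countably many ideals. Let $\Phi$ be the restriction of $\beta\circ\rho\circ E$ to $A$. It is completely positive, $\Phi(I)=0$, and $\Phi(N)\ne0$ for all $N\in\mathcal N$.

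Since $\rho(C_0(X))$ is central in $B_0$, the restriction of $\Phi$ to $C_0(X)$ is a character, given by a point $x$. Applying \ref{basic} c) to vector states, we get $\Phi=\tau\circ\vt_x$ for a completely positive map $\tau$ on $A_x$.

\claim{2}{$\tau$ is an irreducible representation of $A_x$.}

Given $g\in G_x^x$, choose a basic bisection $W\ni g$ and $F\in\cF$ with $x\in F\subseteq{\rm Fix}(W)$. As $x\in F$, the representation $\beta$ kills $\rho(C_0(X\setminus F))$. So it does not kill the central projection $\rho(p_F)$, and $\beta(\rho(p_F))=1$.

Let $u\in C_c(W)$. For $c\in C_0(X)$ the function $|cu-uc|$ vanishes on $F$. Hence $up_F$ commutes with $\cC$, that is, $up_F\in B$. For $a\in A$ it follows that
$$E(au)p_F=E(a)up_F=E(a)E(u)p_F,$$
and so $\Phi(au)=\Phi(a)\Phi(u)$. Also $\vt_x(au)=\vt_x(a)\vt_x(u)$. As $g$ varies, the elements $\vt_x(u)$ span a dense subspace of $A_x$, so $\tau$ is multiplicative. Its range generates $\beta(B_0)$, because the $\beta(\rho(p_F))$ are scalars. This proves the claim.
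\medskip

Put $Q=\ker\tau$. By (\ref{galois}), $\Ind(x,Q)$ contains $I$ and contains no member of $\mathcal N$. Therefore $\Ind(x,Q)=I$. \fim

It remains to describe the topology. Let $\Omega$ be a conjugation invariant set of pairs $(y,Q)$, with $y\in X$ and $Q\in\Prim A_y$. Denote by $\Omega_x$ the set of states of $A_x$ which are weak$^*$ limits, on $A$, of states $\varphi_i$ of $A_{y_i}/Q_i$ with $(y_i,Q_i)\in\Omega$. For $\varphi\in\Omega_x$ let $\pi_\varphi$ be the corresponding GNS representation of $A_x$. An empty intersection of ideals of $A_x$ is understood to be $A_x$.

\begin{theorem}\label{topology}
Let $G$ have property A, and let $Q\in\Prim A_x$. Then $\Ind(x,Q)$ lies in the closure of $\Ind\Omega$ in $\Prim A$ if and only if
$$\bigcap_{\varphi\in\Omega_x}\ker\pi_\varphi\subseteq Q.$$
\end{theorem}

\demo Let $J_y$ be the intersection of the ideals $Q'$ with $(y,Q')\in\Omega$. This is an invariant family, and $I(J)$ is the intersection of the ideals in $\Ind\Omega$. By (\ref{galois}), $\Ind(x,Q)$ is in the closure exactly when $I(J)_x\subseteq Q$.

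For $a\ge0$, weak$^*$ compactness gives
$$\limsup_{y\to x}\|\vt_y(a)+J_y\|=\sup\big(\{0\}\cup\{\varphi(a):\varphi\in\Omega_x\}\big).$$
By \ref{fibers}, the positive elements of $I(J)_x$ are those killed by all $\varphi\in\Omega_x$. Since $I(J)_x$ is an ideal, it equals $\bigcap_\varphi\ker\pi_\varphi$. \fim

To compare with \cite{CN4}, consider the pairs $(S,R)$, where $S$ is a subgroup of an isotropy group and $R\in\Prim C^*(S)$. Give this set Fell's topology, as in \cite[Section 1.3]{CN4}, and identify $(y,Q)$ with $(G_y^y,Q)$. The following statement is Theorem A of that paper, without the hypothesis of local polynomial growth.

\begin{corollary}\label{fell}
Let $G$ be amenable, Hausdorff and second countable, and let $\Sigma$ be trivial. Then $\Ind(x,Q)$ lies in the closure of $\Ind\Omega$ if and only if
$$\bigcap_{(S,R)}\Ind_S^{G_x^x}R\subseteq Q,$$
where $(S,R)$ runs over the pairs in the closure of $\Omega$ with $S\subseteq G_x^x$.
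\end{corollary}

\demo We show that this intersection equals the one in \ref{topology}. Let $\varphi\in\Omega_x$ be the limit of states $\varphi_n$ of $C^*(G_{y_n}^{y_n})/Q_n$. Passing to a subsequence, the groups $G_{y_n}^{y_n}$ converge to a subgroup $S\subseteq G_x^x$. Then $\varphi$ vanishes off $S$, so $\pi_\varphi$ is induced from the GNS representation $\pi$ of $\varphi|_S$. By \cite[1.8]{CN4}, for each primitive $R\supseteq\ker\pi$ the pair $(S,R)$ is a limit of pairs $(G_{y_n}^{y_n},Q_n')$ with $Q_n'\supseteq Q_n$. So $(S,R)$ is in the closure of $\Omega$, and $\ker\pi_\varphi$ is an intersection of ideals appearing in the statement.

Conversely, suppose that $(S,R)$ is the limit of a sequence in $\Omega$, with $S\subseteq G_x^x$. By \cite[1.5]{CN4}, a pure state of $C^*(S)$ with GNS kernel $R$ is a limit, along bisections, of states belonging to the terms of that sequence. Its extension by zero is then some $\varphi\in\Omega_x$, and $\ker\pi_\varphi=\Ind_S^{G_x^x}R$. \fim

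\section{Exact groups and partial endomorphisms}

In this section we show that for group actions the hypothesis of the previous theorems is the weakest possible. Then we return to the algebras of \cite{ER}.

\subsection{A characterization of exact groups}

\begin{theorem}\label{exact}
For a countable group $\Gamma$ the following are equivalent.

a) $\Gamma$ is exact.

b) For every compact metrizable $\Gamma$-space $X$, each primitive ideal of $C(X)\rtimes_r\Gamma$ is induced from a primitive ideal of $C_r^*(\Gamma_x)$, for some stabilizer $\Gamma_x$.

c) For every such $X$, the ideals of $C(X)\rtimes_r\Gamma$ are determined by their fibers.
\end{theorem}

\demo That a) implies b) follows from \ref{reduced} and \ref{EH}. If b) holds, then by (\ref{galois}) each ideal $I$ is the intersection of the ideals $\Ind(x,Q)$ with $Q\supseteq I_x$. This gives c).

Suppose that $\Gamma$ is not exact. A {\it ghost} in $\ell^\infty(\Gamma)\rtimes_r\Gamma\subseteq B(\ell^2(\Gamma))$ is an element whose matrix entries tend to $0$ at infinity. The ghosts form an ideal. By the theorem of Roe and Willett \cite{RW}, failure of property A implies that there is a ghost $b$ which is not compact.

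Choose a separable invariant unital subalgebra $C(X)\subseteq\ell^\infty(\Gamma)$ containing $c_0(\Gamma)$ and with $b\in C(X)\rtimes_r\Gamma$. For each $\gamma\ne1$ we may split $\Gamma$ into three sets, each disjoint from its translate by $\gamma$, and we require that $C(X)$ contain their characteristic functions. Then $\Gamma$ acts freely on $X$, and $\vt_x(a)$ is the value at $x$ of the diagonal of $a$. The compact operators and the ghosts are distinct ideals of $C(X)\rtimes_r\Gamma$. Both have fiber $\C$ on $\Gamma\subseteq X$ and fiber $0$ elsewhere. So c) fails. \fim

For a single groupoid property A is of course not necessary, as a non-exact group acting on a point shows.

\subsection{The algebra $\OX$}

Let $X$ be compact Hausdorff, $U\subseteq X$ open and $\sigma:U\to X$ a local homeomorphism. The algebra $\OX$ of \cite{ER} is built from $\alpha(f)=f\circ\sigma$ and $L(f)(x)=\sum_{\sigma(y)=x}f(y)$, the latter for $f\in C_c(U)$. Consider the Deaconu--Renault groupoid
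$$G_\sigma=\{(x,m-n,y):\sigma^m(x)=\sigma^n(y)\}.$$
It is Hausdorff and \'etale, and its isotropy group at $x$ is $H_x=\{m-n:\sigma^m(x)=\sigma^n(x)\}\subseteq\Z$. The next lemma is well known, and we check it since $X$ need not be metrizable.

\begin{lemma}\label{model}
$G_\sigma$ has property A, and $\OX\cong C_r^*(G_\sigma)$.
\end{lemma}

\demo Given a compact $K\subseteq G_\sigma$, there are a compact $F\subseteq U$ and $N$ such that each element of $K$ is a product of at most $N$ arrows $(x,1,\sigma(x))^{\pm1}$ with $x\in F$. Let $\ell(x)\le\infty$ be the first $j\ge0$ with $\sigma^j(x)\notin F$. Let $\mu_x$ be the average of the point masses at $(x,j',\sigma^{j'}(x))$, where $j'=\min\{j,\ell(x)\}$ and $0\le j<M$. These measures are supported in one compact set, and $\|(x,1,\sigma(x))\mu_{\sigma(x)}-\mu_x\|_1\le2/M$ for $x\in F$. So $\mu_g=\mu_{r(g)}$ satisfies \ref{defA} with $t=2N/M$.

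Send $f\in C(X)$ to itself, and the generator attached to $f\in C_c(U)$ to the function $(x,1,\sigma(x))\mapsto f(x)$. This respects the Toeplitz relations. By \cite[2.3 and 2.6]{ER} it also respects the redundancies, so it defines a surjection $\OX\to C_r^*(G_\sigma)$. The kernel is gauge-invariant and meets $C(X)$ trivially. By \cite[2.8]{ER} such an ideal is zero. \fim

\begin{corollary}\label{partial}
The ideals of $\OX$ correspond bijectively to the invariant upper semicontinuous families of ideals $J_x\subseteq C^*(H_x)$. The same holds for $C_r^*(G_\sigma,\Sigma)$, for any twist $\Sigma$, with $C^*(H_x,\Sigma)$ in place of $C^*(H_x)$.
\end{corollary}

\demo Apply \ref{main} and \ref{model}. \fim

The untwisted case is another form of the main theorem of \cite{Ka}. Let us see how it contains the two bijections of \cite{ER}. For an open invariant set $V$, the ideal generated by $C_0(V)$ has fiber $A_x$ on $V$ and $0$ elsewhere. For any ideal $I$, the set $X'=\{x:I_x\ne A_x\}$ is closed and invariant, by \ref{necessary}. So $I$ comes from an open invariant set exactly when $I_x=0$ for all $x\in X'$.

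This holds if $I$ is gauge-invariant, because the gauge action leaves no nontrivial ideal of $C^*(H_x)$ invariant. It also holds if $\sigma$ is topologically free on $X'$. Indeed, the points $y$ with $H_y=0$ are then dense in $X'$ by Baire's theorem, and at each of them the state $a\mapsto a(y)$ vanishes on $I$. By continuity $a\mapsto a(x)$ vanishes on $I$ for every $x\in X'$, and this state is faithful on $C^*(H_x)$. These are Theorems 3.9 and 4.8 of \cite{ER}.

Finally, the groupoid of $k$ commuting local homeomorphisms of a second countable space is amenable \cite{SW}. So \ref{main}, \ref{EH} and \ref{topology} give all the ideals, and the primitive ideal space, of the twisted algebras whose simplicity was characterized in \cite{ABS}.

\end{document}
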